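\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}

\title[Density of shapes of periodic tori]{Density of shapes of periodic tori in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\frenchspacing

\begin{abstract} Let $n\geq 3$ and let $\Gamma$ be a congruence lattice in $\SL_n(\R)$, for instance $\SL_n(\Z)$. We show that the shapes of the compact orbits of the diagonal group on $\SL_n(\R)/\Gamma$ are dense in the space of unimodular lattices of rank $n-1$. So are the shapes of the unit lattices of the orders in any one totally real abelian field of degree $n$.\end{abstract}

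\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$, $n\geq 3$, and let $A<G$ be the group of positive diagonal matrices, with Lie algebra $\fa\cong\R^{n-1}$. For a lattice $\Gamma<G$, a compact orbit $Ax\subset G/\Gamma$ is called a {\em periodic torus}. Its periods $\{Y\in\fa:\exp(Y)x=x\}$ form a lattice in $\fa$. The class of this lattice up to scaling is a point of $\SL_{n-1}(\R)/\SL_{n-1}(\Z)$, called the {\em shape} of the torus. For $\Gamma=\SL_n(\Z)$, periodic tori come from orders in totally real fields of degree $n$, and the periods are the logarithms of the totally positive units of the order. For the existence and distribution of periodic tori, see \cite{Prasad-Raghunathan, Benoist-Oh, ELMV}.

We consider the question of whether the shapes are dense. Questions of this kind are attributed to Margulis and Gromov (see \cite{David-Shapira}). David and Shapira \cite{David-Shapira} conjectured density for the unit lattices of totally real cubic orders, and found countably many curves in the closure. Dang, Gargava and Li \cite{DGL} proved this conjecture, together with density for the periodic tori of $\SL_3(\R)/\SL_3(\Z)$. To our knowledge, density was not known for any $n\geq 4$, nor for any cocompact lattice.

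Let $F$ be a totally real number field with ring of finite adeles $\mathbb{A}_f$. Let $\bG$ be an $F$-form of $\SL_n$ such that $\bG(F_{v_0})=G$ for one real place $v_0$ and $\bG(F_v)$ is compact for the other real places $v$. A {\em congruence lattice} in $G$ is a group of the form $\bG(F)\cap K$, where $K<\bG(\mathbb{A}_f)$ is compact and open. By Margulis' arithmeticity theorem \cite{Margulis}, every lattice in $G$ is commensurable with one of these. A sequence of periodic tori {\em equidistributes} if their $A$-invariant probability measures converge weakly to the $G$-invariant probability measure.

\begin{theorem}\label{main} Let $\Gamma<\SL_n(\R)$, $n\geq 3$, be a congruence lattice. Then the shapes of the periodic tori in $\SL_n(\R)/\Gamma$ are dense in $\SL_{n-1}(\R)/\SL_{n-1}(\Z)$. Moreover, every point of this space is the limit of the shapes of an equidistributing sequence of periodic tori. An arbitrary lattice in $\SL_n(\R)$ has a finite-index subgroup for which the same conclusions hold.\end{theorem}

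Theorem \ref{main} covers $\SL_n(\Z)$ as well as the cocompact congruence lattices coming from division algebras and hermitian forms. The statement on unit lattices is Corollary \ref{orders}. It proves the analogue of the David--Shapira conjecture in every degree, and within a single field.

We start from the method that Tsouvalas \cite{Tsouvalas} uses to separate abelian subgroups of linear groups. One regards a diagonalizable abelian group as a group of units, and Chevalley's theorem \cite{Chevalley} supplies a finite ring in which only high powers can become trivial. This produces a congruence subgroup {\em contained in} a prescribed finite-index subgroup $V$. An inclusion says nothing about shapes, so here we need a congruence that cuts out a scalar multiple of $V$ {\em exactly}. Proposition \ref{exact} provides one whenever the finite rings can be taken of $p$-power order for a single prime $p$. We arrange this by choosing a torus with a cyclic symmetry, and strong approximation then turns the congruence into a periodic torus. Chevalley's theorem in its usual form handles the lattices that are not congruence.

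\section{Proof of Theorem \ref{main}}

Let $p$ be a prime, $\cE$ a finite product of finite extensions of $\Q_p$, and $\cO$ the maximal order of $\cE$. We have $\cE=\Q_p\oplus\cE^0$, where $\cE^0$ is the kernel of the trace. Let $\ell:\cO^{\times}\rightarrow\cE$ be the $p$-adic logarithm. It is a homomorphism whose kernel is the torsion subgroup. For $b\geq 2$ it maps $1+p^b\cO$ bijectively onto $p^b\cO$, with inverse $\exp$. It maps elements of norm $\pm1$ into $\cE^0$. For a multiplicative abelian group $V$, we write $V^m$ for the subgroup of $m$-th powers.

We say that a finitely generated group $U<\cO^{\times}$ has the {\em Chevalley property at $p$} if for every $a$ there is $b$ such that each $u\in U$ that is trivial in the finite ring $\cO/p^b\cO$ is, up to torsion, a $p^a$-th power in $U$. This says that $\cE$ induces the pro-$p$ topology on $\ell(U)$. Since $\ell(U)\otimes\Z_p$ is compact, the property holds if and only if
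\begin{equation}\label{inj}\ell(U)\otimes_{\Z}\Z_p\longrightarrow\cE\quad\textup{is injective.}\end{equation}

\begin{proposition}\label{exact} Let $U<\cO^{\times}$ be a finitely generated group of elements of norm $\pm1$ with the Chevalley property at $p$. Consider its finite-index subgroup $U_1:=U\cap\Z_p^{\times}(1+p^2\cO)$. For every subgroup $V<\ell(U_1)$ of $p$-power index, there is a $\Z_p$-lattice $\Lambda$ in $\cE^0$ such that, for all large $a$, the lattice $R_a:=\Z_p\oplus p^a\Lambda$ is a subring of $\cO$ and
$$\ell(U\cap R_a^{\times})=p^aV.$$\end{proposition}

\begin{proof} Let $\Lambda$ be the direct sum of $\Z_pV$ and a lattice in a complement of $\Q_pV$ in $\cE^0$. Set $J_a:=p^a(\Z_p\oplus\Lambda)$, and choose $c\geq 0$ with $p^c\cO\subset J_0\subset p^{-c}\cO$. For $a\geq 3c+2$ we have
$$J_a\subset p^2\cO,\qquad J_aJ_a\subset p^{2a-2c}\cO\subset p^2J_a.$$
Hence $R_a=\Z_p+J_a$ is a subring of $\cO$. Moreover, $Y^j/j!\in J_a$ for all $Y\in J_a$ and $j\geq 1$, so $\exp$ and $\ell$ are inverse bijections between $J_a$ and $1+J_a$. In particular, $1+J_a$ is a group. An element $z+Y$, with $z\in\Z_p$ and $Y\in J_a$, can be a unit only if $z\in\Z_p^{\times}$. Therefore
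\begin{equation}\label{units}R_a^{\times}=\Z_p^{\times}(1+J_a)=\Z_p^{\times}\exp(p^a\Lambda).\end{equation}

We now check that
\begin{equation}\label{cut}U\cap R_a^{\times}=\{u\in U_1:\ell(u)\in p^a\Lambda\}.\end{equation}
Let $u\in U\cap R_a^{\times}$, and write $u=z\exp(Y)$ as in (\ref{units}). Then $u\in U_1$ and $\ell(u)=\ell(z)+Y$. Both $\ell(u)$ and $Y$ have trace zero, so $\ell(z)=0$ and $\ell(u)\in p^a\Lambda$. Conversely, let $u=zw\in U_1$, with $z\in\Z_p^{\times}$ and $w\in 1+p^2\cO$, and suppose that $\ell(u)\in p^a\Lambda$. The element $w\exp(-\ell(u))$ of $1+p^2\cO$ has logarithm $-\ell(z)\in\Q_p$, so it belongs to $\Z_p^{\times}$. Thus $u\in R_a^{\times}$ by (\ref{units}).

By (\ref{cut}) and the choice of $\Lambda$, we have $\ell(U\cap R_a^{\times})=\ell(U_1)\cap p^a\Z_pV$. By (\ref{inj}), this intersection may be computed in $\ell(U_1)\otimes\Z_p$. There it equals $p^aV$, because $\ell(U_1)/p^aV$ is a finite $p$-group.\end{proof}

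Now fix $F$, $\bG$ and a congruence lattice $\Gamma=\bG(F)\cap K$ as in the introduction. By the classification of the forms of $\SL_n$ \cite[\S2.3]{Platonov-Rapinchuk}, there is a central simple algebra $B$ of degree $n$ over a field $L$ such that one of the following holds.
\begin{itemize}
\item {\em Inner type:} $L=F$ and $\bG=\SL_1(B)$.
\item {\em Outer type:} $L/F$ is quadratic and $\bG=\mathsf{SU}(B,\tau)$, where $\tau$ is an involution of $B$ inducing the non-trivial automorphism of $L/F$.
\end{itemize}
Call a place $v$ of $F$ {\em split} if $L_w=F_v$ for a place $w$ of $L$ above $v$. In that case $\bG(F_v)=\SL_1(B_w)$, where $B_w:=B\otimes_LL_w$. For real $v$ this group is non-compact, as $n\geq 3$. Hence $v_0$ is the only split real place, and $B$ is unramified above it.

\begin{lemma}\label{torus} There is a totally real cyclic extension $E_0/F$ of degree $n$ with the following properties.
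\begin{enumerate}
\item[(i)] $E_0\otimes_FF_{v_1}$ is a field for some finite split place $v_1$. In particular, $E:=E_0\otimes_FL$ is a field.
\item[(ii)] $E$ embeds in $B$ as an $L$-algebra. In the outer case, $\tau$ preserves $E$ and is trivial on $E_0$.
\end{enumerate}\end{lemma}

\begin{proof} Choose a finite set $S$ of places of $F$ that contains the real places and at least one finite split place, and outside which $B$ and $L/F$ are unramified and $\bG$ is quasi-split. By the Grunwald--Wang theorem \cite[Chapter X]{Artin-Tate}, given positive integers $n_v$, $v\in S$, equal to $1$ at the real places, there is a cyclic extension of $F$ of degree $\mathrm{lcm}(n_v)$ with local degrees $n_v$. We obtain $E_0$ by taking $n_v=n$ at the finite split places of $S$ and $n_v=1$ at its other places. Then (i) holds.

For every split place $v$, the algebra $E_0\otimes_FF_v$ embeds in $B_w$. Indeed, either $B_w$ is a matrix algebra, or $v\in S$ is finite and $E_0\otimes_FF_v$ is a field of degree $n$ over $F_v$. In the inner case, (ii) follows from the Albert--Brauer--Hasse--Noether theorem.

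In the outer case, let $\sigma$ generate $\mathrm{Gal}(E/E_0)$. We use the following theorem of Prasad and Rapinchuk \cite[Theorem 4.1]{Prasad-Rapinchuk}: if $E/L$ is a field extension of degree $n$ with an involution $\sigma$ extending $\tau|_L$, then $(E,\sigma)$ embeds in $(B,\tau)$ over $L$, provided that it does so after tensoring with $F_v$ for every place $v$ of $F$. At a split place, $B\otimes_FF_v=B_w\times B_w^{\mathrm{op}}$ with $\tau$ exchanging the factors, and the previous paragraph gives the local embedding.

At a non-split place $v$, the algebra $L_v:=L\otimes_FF_v$ is a field, $B\otimes_FF_v$ is a matrix algebra over $L_v$, and $\tau$ is adjoint to a hermitian form $h_v$. If $v\in S$, then $E\otimes_FF_v=L_v^n$ embeds as the algebra of diagonal matrices in an orthogonal basis for $h_v$. If $v\notin S$, let $\beta$ generate the inverse different of $E_0\otimes_FF_v$ over $F_v$, and consider the $L_v$-valued hermitian form $\mathrm{Tr}(\beta x\sigma(y))$ on $E\otimes_FF_v$. The maximal order is self-dual for this form and $L_v/F_v$ is unramified, so the form has maximal Witt index. So does $h_v$, because $\bG$ is quasi-split at $v$. The two forms are therefore similar, and the action of $E\otimes_FF_v$ on itself by multiplication gives the local embedding.\end{proof}

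The subfield $E\subset B$ defines a maximal $F$-torus $\bT<\bG$ with $\bT(F)=\bG(F)\cap E$. The cyclic group $\Delta:=\mathrm{Gal}(E/L)$ acts on $\bT$ by $F$-automorphisms. At a split place $v$, the group $\bT(F_v)$ consists of the elements of norm one in $E\otimes_LL_w=E_0\otimes_FF_v$. Thus $\bT(F_{v_1})$ is compact and $\bT$ is anisotropic over $F$, while $\bT$ splits at $v_0$. Conjugating $\Gamma$ in $G$ does not affect Theorem \ref{main}, so we may assume that $A$ is the identity component of $\bT(F_{v_0})$. Then $\Delta$ acts on $A$ by permuting the diagonal entries simply transitively. By Dirichlet's unit theorem for tori \cite[\S4.5]{Platonov-Rapinchuk},
$$U_0:=A\cap\bT(F)\cap\cO_E^{\times}$$
is a lattice in $A$, where $\cO_E$ is the ring of integers of $E$. This lattice is $\Delta$-invariant.

Let $p$ be a large prime that splits completely in $E$; there are infinitely many. Let $\fp$ be a place of $F$ above $p$, let $w$ be a place of $L$ above $\fp$, and set $\cE:=E\otimes_LL_w\cong\Q_p^n$. As $p$ is large, $B_w$ is a matrix algebra, and its simple module is free of rank one over $\cE$. We may therefore identify $\bG(F_{\fp})$ with $H:=\SL(\cE)\cong\SL_n(\Q_p)$, with $\bT(F_{\fp})$ acting on $\cE$ by multiplication. Again as $p$ is large, $K=K^{\fp}\times K_{\fp}$, where $K^{\fp}$ is a compact open subgroup of the finite adelic points away from $\fp$, and $K_{\fp}<H$ is the stabilizer of a $\Z_p$-lattice $M\subset\cE$. Set
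$$\Gamma_{\fp}:=\bG(F)\cap K^{\fp},\qquad U:=U_0\cap\Gamma_{\fp}.$$
Then $U$ has finite index in $U_0$. We regard it both as a lattice in $A$ and as a torsion-free group of elements of norm one in $\cO^{\times}$.

The next proof is the argument of Ax \cite{Ax} and Brumer \cite{Brumer}, applied to $\bT$. It relies on Brumer's theorem that the $p$-adic logarithms of multiplicatively independent algebraic elements of $\Z_p^{\times}$ are linearly independent over the field $\overline{\Q}\subset\overline{\Q}_p$ of algebraic numbers.

\begin{lemma}\label{leopoldt} The group $U$ has the Chevalley property at $p$.\end{lemma}

\begin{proof} By (\ref{inj}), it suffices to show that the $\Delta$-equivariant map $U_0\otimes_{\Z}\overline{\Q}_p\rightarrow\cE\otimes_{\Q_p}\overline{\Q}_p$ induced by $\ell$ is injective. If it is not, its kernel contains an eigenvector of $\Delta$. The representation $U_0\otimes\R\cong\fa$ is contained in the regular representation of $\Delta$. Hence the eigenspaces of $\Delta$ in $U_0\otimes\overline{\Q}_p$ are lines, and they are defined over $\overline{\Q}$. We obtain a relation $\sum_i c_i\ell(u_i)=0$, where $u_1,\ldots,u_{n-1}$ is a basis of $U_0$ and the $c_i\in\overline{\Q}$ are not all zero. The first coordinate of $\cE=\Q_p^n$ restricts to a field embedding $\iota:E\rightarrow\Q_p$, so the numbers $\iota(u_i)\in\Z_p^{\times}$ are algebraic and multiplicatively independent. The first coordinate of the relation contradicts Brumer's theorem.\end{proof}

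With $U_1<U$ as in Proposition \ref{exact}, we can now prescribe the periods exactly.

\begin{theorem}\label{main2} For every subgroup $V<U_1$ of $p$-power index, there are elements $g_b\in\Gamma_{\fp}$ such that
$$A\cap g_b\Gamma g_b^{-1}=V^{p^{nb}}$$
for all large $b$, and the periodic tori $Ag_b\Gamma$ equidistribute in $G/\Gamma$ as $b\rightarrow\infty$.\end{theorem}

\begin{proof} The map $\ell$ is injective on $U$. Hence Proposition \ref{exact} and Lemma \ref{leopoldt} give lattices $R_a=\Z_p\oplus p^a\Lambda$, $a\geq 0$, such that for large $a$ the lattice $R_a$ is a ring and $U\cap R_a^{\times}=V^{p^a}$.

Since $\cE=\Q_p^n$, there is $t\in\cE^{\times}$ such that $tR_0$ and $M$ have the same volume. Choose $h\in H$ with $hM=tR_0$. Let $s\in H$ act by $p^{1-n}$ on the line $\Q_pt$ and by $p$ on the hyperplane $t\cE^0$. Then
\begin{equation}\label{move}s^bhM=s^b(tR_0)=p^{(1-n)b}\,tR_{nb}.\end{equation}

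The group $\bG$ is simply connected, and both $G$ and $H$ are non-compact. By strong approximation \cite[Theorem 7.12]{Platonov-Rapinchuk}, $\Gamma_{\fp}$ has dense image in $G$ and dense image in $H$. Choose $g_b\in\Gamma_{\fp}$ with image in $s^bhK_{\fp}$. As $\Gamma$ is the stabilizer of $M$ in $\Gamma_{\fp}$, it follows from (\ref{move}) that $g_b\Gamma g_b^{-1}$ is the stabilizer of $tR_{nb}$ in $\Gamma_{\fp}$.

An element of $A\cap g_b\Gamma g_b^{-1}$ lies in $\bT(F)$ and in a compact subgroup of $\bG(\mathbb{A}_f)$. It is thus a unit of $\cO_E$, and it belongs to $U$. For large $b$ the lattice $R_{nb}$ is a ring, so multiplication by $u\in U$ stabilizes $tR_{nb}$ if and only if $u\in R_{nb}^{\times}$. We conclude that
$$A\cap g_b\Gamma g_b^{-1}=U\cap R_{nb}^{\times}=V^{p^{nb}}.$$
In particular, $Ag_b\Gamma$ is compact. Let $\mu_b$ be its $A$-invariant probability measure, and let $\mu$ be the $G$-invariant probability measure on $G/\Gamma$. It remains to prove the following.

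\begin{claim}\label{claim} For every $f\in C_c(G/\Gamma)$ we have $\int f\,d\mu_b\rightarrow\int f\,d\mu$.\end{claim}

\noindent{\em Proof of Claim \ref{claim}.} The group $\Gamma_{\fp}$ is a lattice in $G\times H$. Equip $X:=(G\times H)/\Gamma_{\fp}$ with its invariant probability measure. Since $\Gamma_{\fp}$ is dense in $H$, we have $K_{\fp}\backslash X=G/\Gamma$; let $\pi:X\rightarrow G/\Gamma$ be the projection. Since $\Gamma_{\fp}$ is dense in $G$, the action of $H$ on $X$ is ergodic, hence mixing by the Howe--Moore theorem \cite{Howe-Moore}. The function $\varphi(x):=f(\pi(h^{-1}x))$ belongs to $C_c(X)$ and has integral $\int f\,d\mu$. It is invariant under $K':=hK_{\fp}h^{-1}$, the stabilizer of $tR_0$ in $H$.

Let $C$ be the closure of $U$ in $\bT(F_{\fp})$. This group is compact. It is also open in $\bT(F_{\fp})$, because $\ell(U)$ spans $\cE^0$ by Lemma \ref{leopoldt}. Embed $U$ diagonally in $A\times C$ and consider the $A$-equivariant map
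$$(A\times C)/U\longrightarrow G/\Gamma,\qquad(\alpha,c)\longmapsto\pi\big((\alpha,h^{-1}s^{-b}c)\Gamma_{\fp}\big).$$
It is locally constant in $c$, and for $c=u\in U$ its value is $\alpha u^{-1}g_b\Gamma$. Its image is therefore $Ag_b\Gamma$, and it sends the Haar probability measure to $\mu_b$. Consequently, $\int f\,d\mu_b$ is the average of
$$I_b(\alpha):=\int_C\varphi\big((\alpha,s^{-b}c)\Gamma_{\fp}\big)\,dc$$
over $\alpha$ in a fundamental domain for $U$ in $A$. By dominated convergence, it suffices to show that $I_b(\alpha)\rightarrow\int\varphi$ for each $\alpha$.

Let $P$ be the stabilizer of the line $\Q_pt$ in $K'$. It stabilizes $\Z_pt$ and $tR_0$, hence also $tR_{nb}=\Z_pt+p^{nb}tR_0$. By (\ref{move}), $s^{-b}Ps^b<K'$. Thus, with Haar probability measures on $P$ and $C$,
$$I_b(\alpha)=\int_P\int_C\varphi\big((\alpha,s^{-b}kc)\Gamma_{\fp}\big)\,dc\,dk.$$
The Lie algebra of $P$ has codimension $n-1$ in that of $H$. It meets the Lie algebra $\cE^0$ of $C$ trivially, since $Y\in\cE^0$ and $Yt\in\Q_pt$ force $Y=0$. Hence the product map $P\times C\rightarrow H$ is a local isomorphism of $p$-adic manifolds, and the image of $dk\,dc$ has a bounded, compactly supported density on $H$.

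Fix $\varepsilon>0$. By uniform continuity, there is a compact neighbourhood $N$ of the identity in $G$ such that $|\varphi(gx)-\varphi(x)|\leq\varepsilon$ for all $g\in N$ and $x\in X$. Averaging over $N$ as well, we find a bounded probability density $\psi$ on $X$, independent of $b$, such that
$$\Big|I_b(\alpha)-\int_X\varphi(s^{-b}x)\psi(x)\,dx\Big|\leq\varepsilon.$$
By mixing, the last integral tends to $\int\varphi$. This proves Claim \ref{claim}, and with it the theorem.\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $\Omega$ be a lattice in $\fa$, and use a basis of $\Omega$ to identify $\SL(\fa)$ with $\SL_{n-1}(\R)$. For $\gamma\in\SL_{n-1}(\Z[\frac1p])$ and large $j$, the lattice $p^j\gamma\Omega$ has $p$-power index in $\Omega$. As $\SL_{n-1}(\Z[\frac1p])$ is dense in $\SL_{n-1}(\R)$, the sublattices of $p$-power index in $\Omega$ have dense shapes. By a diagonal argument, it is therefore enough to find $\Omega$ and $p$ such that the shape of each of these sublattices is the common shape of an equidistributing sequence of periodic tori.

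\smallskip

\noindent{\em Case 1. The lattice is a congruence lattice.}

\smallskip

By Theorem \ref{main2}, we may take for $\Omega$ the preimage of $U_1$ under $\exp:\fa\rightarrow A$.

\smallskip

\noindent{\em Case 2. The lattice is arbitrary.}

\smallskip

Call it $\Gamma_0$, and let $\Gamma$ be a congruence lattice commensurable with $\Gamma_0$. Choose a normal subgroup $\Gamma'$ of $\Gamma$, of finite index $m$, that is contained in $\Gamma_0$. Carry out the construction above for $\Gamma$, with a prime $p$ not dividing $m$.

The group $\cO_E[\frac1p]^{\times}$ is finitely generated and $U_1^m$ has finite index in $U$. Hence there is $r\geq 1$ such that every element of $U$ that is an $r$-th power in $\cO_E[\frac1p]^{\times}$ belongs to $U_1^m$. By Chevalley's theorem, in the form \cite[Proposition 2]{Tsouvalas}, there is a homomorphism from $\cO_E[\frac1p]$ to a finite ring such that every unit mapping to $1$ is an $r$-th power of a unit. Mapping to $1$ is a congruence condition at places prime to $p$. So there is an open normal subgroup $K_1<K^{\fp}$ with
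$$W:=U\cap K_1\subset U_1^m.$$
We show that the finite-index subgroup $\Gamma_1:=\Gamma'\cap K_1$ of $\Gamma_0$ has the required properties.

Let $V$ and $g_b$ be as in Theorem \ref{main2}, with $b$ large, and set $V_b:=V^{p^{nb}}$. Since $g_b$ normalizes $K_1$, we have $A\cap g_b\Gamma_1g_b^{-1}\subset W\cap V_b$. Conversely, let $\gamma\in W\cap V_b$ and write $\gamma=u^m$ with $u\in U_1$. As $U_1/V_b$ is a $p$-group, $u\in V_b$. Then $g_b^{-1}\gamma g_b$ is an $m$-th power in $\Gamma$, so it lies in $\Gamma'$, and hence in $\Gamma_1$. Let $W'/W$ be the Sylow $p$-subgroup of the finite group $U_1/W$. For large $b$ we obtain
$$A\cap g_b\Gamma_1g_b^{-1}=W\cap V_b=(W'\cap V)^{p^{nb}}.$$
The index of $W'$ in $U_1$ is prime to $p$. Therefore, as $V$ varies, $W'\cap V$ runs through all subgroups of $p$-power index in $W'$.

Finally, $G/\Gamma_1\rightarrow G/\Gamma$ is a finite cover. Any weak limit of the invariant probability measures on the tori $Ag_b\Gamma_1$ is thus an $A$-invariant probability measure projecting to $\mu$. Such a measure is absolutely continuous. It equals the $G$-invariant probability measure, since $A$ acts ergodically on $G/\Gamma_1$ by \cite{Howe-Moore}. We may take for $\Omega$ the preimage of $W'$ in $\fa$.\end{proof}

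\begin{rmk} The factor $p^a$ in Proposition \ref{exact} is needed, because not every finite-index group of units is the unit group of an order. For example, the ring of integers of the cubic field $\Q(\epsilon)$, where $\epsilon=2\cos(2\pi/7)$, is $\Z[\epsilon]$, and $\epsilon$ is a unit. Hence no proper subgroup of $\Z[\epsilon]^{\times}$ containing $\epsilon$ is the unit group of an order.\end{rmk}

Proposition \ref{exact} also applies to number fields of any signature. Let $k$ be a number field of unit rank $r$. The {\em unit lattice} of an order in $k$ is the image of its unit group under Dirichlet's logarithmic map. Leopoldt's conjecture for $k$ at $p$ is the assertion (\ref{inj}) for $U=\cO_k^{\times}$ and $\cE=k\otimes\Q_p$. Brumer \cite{Brumer} proved it for every $p$ when $k$ is abelian over $\Q$ or over an imaginary quadratic field.

\begin{corollary}\label{orders} Let $k$ be a number field of unit rank $r\geq 2$ that satisfies Leopoldt's conjecture at some prime $p$. Then the shapes of the unit lattices of the orders in $k$ are dense in $\SL_r(\R)/\SL_r(\Z)$. In particular, this holds for every totally real abelian field of degree $n\geq 3$.\end{corollary}

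\begin{proof} Apply Proposition \ref{exact} to $U=\cO_k^{\times}$ and $\cE=k\otimes\Q_p$. Each ring $R_a$ contains $p^j\cO$ for some $j$. Hence $\cO_k\cap R_a$ is an order in $k$, and its unit group is $U\cap R_a^{\times}$. Both $\ell$ and Dirichlet's map have the torsion subgroup of $U$ as their kernel. Thus, if $\Omega$ is the image of $U_1$ under Dirichlet's map, every sublattice of $p$-power index in $\Omega$ is, up to scaling, the unit lattice of an order in $k$. These sublattices have dense shapes, as in the proof of Theorem \ref{main}.\end{proof}

The orders constructed here are far from maximal, and the method does not decide whether the unit lattices of maximal orders have dense shapes. We also do not know whether the passage to a finite-index subgroup in the last assertion of Theorem \ref{main} can be avoided.

\subsection*{Acknowledgements} The use of Chevalley's theorem to control abelian subgroups by congruences is taken from \cite{Tsouvalas}. Passing to suborders in order to change the shape appears, for cubic fields, in \cite{DGL}. The proof of Claim \ref{claim} follows Margulis' thickening argument (see \cite{Eskin-McMullen}), and a related equidistribution theorem for $n=2$ is due to Aka and Shapira \cite{Aka-Shapira}.

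\end{document}
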